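\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tors}{Tors}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Topology and Birational Geometry of\\ Rationally Connected 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two nonsingular projective rationally connected 3-folds have
diffeomorphic nonsingular proper models if and only if their Brauer groups
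are isomorphic. The models are Moishezon manifolds, made by blowing up curves
and flopping, and the diffeomorphism respects Chern classes. Thus the
Artin--Mumford invariant is the only topological birational invariant of these
3-folds. For conic bundles with trivial Brauer group we can stay among
projective Mori fibre spaces. In particular, a birationally rigid standard
conic bundle can be diffeomorphic to a rational one. This disproves the
conjectures of Brown, Corti and Zucconi that rationality, rigidity and
pliability of 3-fold Mori fibre spaces are topological.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Rationally connected 3-folds and their models}

We work over $\C$. A nonsingular projective rationally connected 3-fold $X$
is simply connected and has $H^i(X,\oo_X)=0$ for $i>0$. Its Brauer group is
therefore
\[
\Br X=\Tors H^3(X,\z).
\]
This group is a birational invariant, and it depends only on the manifold
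underlying $X$. Artin and Mumford \cite{AM72} used it to construct unirational
3-folds that are not rational. We ask whether the manifold carries any other
birational information.

\begin{dfn}
A \emph{model} of $X$ is a compact complex manifold bimeromorphic to $X$, that
is, a nonsingular proper algebraic space birational to $X$. It need not be
projective.

For compact complex 3-folds $X$ and $Y$, we write $X\approx Y$ if there is an
orientation preserving diffeomorphism between them under which the two almost
complex structures are homotopic.
\end{dfn}

\noindent Such a diffeomorphism identifies the cohomology rings, the
topological tangent bundles and all the Chern classes.

\subsection{Topological birational invariants}

Our main result answers the question completely.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be nonsingular projective rationally connected 3-folds. The
following are equivalent.
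\begin{enumerate}
\item The groups $\Br X$ and $\Br Y$ are isomorphic.
\item Some model of $X$ is diffeomorphic to some model of $Y$.
\item There are models $X^+\approx Y^+$ of $X$ and $Y$, each obtained by a
sequence of blowups of nonsingular curves, followed by the flop of finitely
many disjoint $(-1,-1)$-curves.
\end{enumerate}
In particular, $X$ has a model diffeomorphic to a model of $\p^3$ if and only
if $H^3(X,\z)$ is torsion free.
\end{thm}

\noindent The last statement applies, for instance, to every nonsingular cubic
or quartic 3-fold. A flop is a blowup followed by a blowdown, so we obtain the
following.

\begin{cor}
Let $I$ be any invariant of compact complex 3-folds that is constant on
$\approx$-classes and is unchanged by blowing up a nonsingular curve. For $X$
projective and rationally connected, $I(X)$ depends only on the group $\Br X$.
In particular, $I(X)=I(\p^3)$ whenever $\Br X=0$.
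\end{cor}

\subsection{Mori fibre spaces}

We use the terminology of Brown, Corti and Zucconi \cite{BCZ04}. A birational
map of Mori fibre spaces is \emph{square} if it restricts to isomorphisms
between general fibres. The \emph{pliability} of $X/S$ is the set of Mori fibre
spaces birational to $X$, taken up to square birational maps, and $X/S$ is
\emph{birationally rigid} if this set is a point. A \emph{standard} conic
bundle is a Mori fibre space over a surface whose total space is a nonsingular
projective 3-fold.

Conjectures 8, 9 and 10 of \cite{BCZ04} predict that the rationality, the
rigidity and the pliability of a 3-fold Mori fibre space depend only on its
diffeomorphism type. The standing assumption there is that the base is
rational. The models in Theorem~\ref{thm:main} need not be Mori fibre spaces,
so these conjectures need a separate argument.

\begin{thm}\label{thm:cb}
Let $X/S$ and $Y/T$ be standard conic bundles over rational surfaces, with
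$\Br X=\Br Y=0$. Assume that their discriminants are nonempty and have the same
arithmetic genus. Then they are square birational to standard conic bundles
$X'/S'$ and $Y'/T'$ with $X'\approx Y'$.
\end{thm}

\begin{cor}\label{cor:bcz}
Every $X/S$ as in Theorem~\ref{thm:cb} is square birational to a standard conic
bundle that is diffeomorphic to a rational standard conic bundle. Some of these
$X/S$ are birationally rigid. Hence Conjectures 8, 9 and 10 of \cite{BCZ04} are
all false.
\end{cor}

\noindent In Section~\ref{sec:dp4} we observe that the conjecture on
rationality already fails in Picard rank~2.

\subsection{Known results}

Simply connected 6-manifolds were classified by Wall \cite{Wal66}, Jupp
\cite{Jup73} and Zhubr \cite{Zhu01}. We use the classification in the form
given by Kreck \cite{Kre99}. Hao, Su and Yang \cite{HSY26} give numerical
criteria for nonsingular simply connected 3-fold Mori fibre spaces with torsion
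free homology to be diffeomorphic. The topological part of
Sections~\ref{sec:cb} and~\ref{sec:dp4} is close to their work. What we add
there is the choice of birational models with matching invariants.

It has long been known that a rational 3-fold can be diffeomorphic to a
$\p^1$-bundle over an irrational surface; see \cite[4.2.4]{Kol98}. Such a
bundle is not rationally connected. Cheltsov and Grinenko \cite{CG17} showed
that rigidity is not an open condition in families of singular Fano 3-folds.
In the positive direction, quantum cohomology, which uses more than the almost
complex manifold, does obstruct rationality. Cavenaghi, Katzarkov, Pomerleano
and Zhang \cite{CKPZ26} use it to prove Shokurov's rationality criterion for
conic bundles.

Flopping curves to make Moishezon 3-folds with unexpected intersection forms is
a classical device; see \cite{Kol91}. The study of flops through their bordism
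classes goes back to Totaro \cite{Tot00}.

\subsection{The method}

With $G=H_2(X,\z)$, the manifold $X$ is determined by its Euler number and a
bordism class over $K(G,2)$. A flop cannot change the quadratic form
$(x,y)\mapsto c_1xy$. We prove that this form, refined to allow for torsion in
$G$, is essentially all that flops preserve (Proposition~\ref{pro:flops}). The
proof of this topological statement is in the Appendix.

Two geometric tasks remain. We make the quadratic forms of $X$ and $Y$ agree by
blowing up elliptic curves. We then need $(-1,-1)$-curves in prescribed
homology classes. We start with very free curves and blow up one more curve,
which meets each of them in the right number of points. Enough very free curves
exist by theorems of Voisin \cite{Voi06} and Tian--Zong \cite{TZ14}.

\subsection{What remains open}

We do not know whether the models in Theorem~\ref{thm:main} can always be
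chosen projective, for example when $X$ is a quartic and $Y=\p^3$. Also, our
diffeomorphisms come from surgery. We prove nothing about the constancy of
rationality in smooth projective families of 3-folds.

\section{The bordism class of a 3-fold}\label{sec:bord}

Homology has integer coefficients unless we say otherwise. A
\emph{$(-1,-1)$-curve} is a nonsingular rational curve with normal bundle
$\oo(-1)^{\oplus2}$. Its flop always exists as a complex manifold.

\subsection{Bordism and diffeomorphism}

\begin{dfn}
A \emph{pair} $(G,c)$ is a finitely generated abelian group $G$ with a
surjective homomorphism $c\colon G\to\z$. We write $K(G)=K(G,2)$, and $L_c$ for
the complex line bundle on $K(G)$ with first Chern class $c$. We denote by
$\Omega(G,c)$ the bordism group of closed oriented smooth 6-manifolds $M$ with
a map $u\colon M\to K(G)$ and a spin structure on $TM\oplus u^*L_c$.
\end{dfn}

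\noindent This group is functorial for homomorphisms compatible with $c$. If
$M$ is simply connected, a homomorphism $\psi\colon H_2(M)\to G$ with
$c\psi\equiv w_2(M)$ mod~2 determines both $u$, up to homotopy, and the spin
structure. So it determines a class $[M,\psi]$. In particular, a simply
connected compact complex 3-fold $X$ with $c_1(X)$ primitive has a class
\[
[X]\in\Omega\bigl(H_2(X),c_1(X)\bigr).
\]

\begin{thm}[Kreck]\label{thm:kreck}
Let $X$ and $Y$ be simply connected compact complex 3-folds with the same Euler
number, and suppose that the pairs $(H_2,c_1)$ of both are identified with
$(G,c)$. If $[X]=[Y]$ in $\Omega(G,c)$, then $X\approx Y$.
\end{thm}

\noindent Indeed, both manifolds have normal 2-type $K(G)\times B\mathrm{Spin}$,
mapped to $BO$ by the sum of $L_c$ and the universal bundle, and the hypothesis
says that their normal 2-smoothings are bordant. By
\cite[Theorem~D and Section~7]{Kre99} there is a diffeomorphism compatible with
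the smoothings. It preserves the orientation and $c_1$. On a simply connected
oriented 6-manifold, $c_1$ determines an almost complex structure up to
homotopy \cite[Theorem~9]{Wal66}.

\subsection{Invariants of a bordism class}

A class $\alpha\in\Omega(G,c)$, represented by $u\colon M\to K(G)$, has
\emph{characteristic numbers} $x^3[\alpha]$ and $p_1x[\alpha]$, for
$x\in\Hom(G,\z)=H^2(K(G))$. It also has the invariant
\[
q(\alpha)=u_*\bigl(u^*c\cap[M]\bigr)\in H_4(K(G)).
\]
We write $q(X)$ for $q([X])$. When $G$ is free, $q(X)$ is just the form
$c_1xy$. For $\beta,\gamma\in G=H_2(K(G))$ we denote the Pontryagin product by
$\beta\gamma\in H_4(K(G))$. It is bilinear and symmetric, and
\[
\langle xy,\beta\gamma\rangle=x(\beta)y(\gamma)+x(\gamma)y(\beta).
\]

For $\gamma\in\ker c$, let $\theta(\gamma)\in\Omega(G,c)$ be the class of the
spin manifold $\p^3$ with the homomorphism that sends a line to $\gamma$. Its
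characteristic numbers are
\begin{equation}\label{eq:theta}
x^3[\theta(\gamma)]=x(\gamma)^3,\qquad p_1x[\theta(\gamma)]=4x(\gamma).
\end{equation}
The next two statements are proved in the Appendix.

\begin{lem}\label{lem:bord}
Let $(G,c)$ be a pair.
\begin{enumerate}
\item If $G$ is free, an element of $\Omega(G,c)$ is determined by its
characteristic numbers.
\item For every $\alpha\in\Omega(G,c)$, the class $q(\alpha)$ is a sum of
products $\beta\gamma$. In particular $c^3[\alpha]$ is even.
\item For all $\gamma,\delta\in\ker c$ we have
$\sum_{k=0}^4(-1)^k\binom4k\,\theta(\gamma+k\delta)=0$.
\end{enumerate}
\end{lem}

\begin{pro}\label{pro:flops}
If $\alpha\in\Omega(G,c)$ satisfies $q(\alpha)=0$ and $p_1c[\alpha]=0$, then
$\alpha$ is an integral linear combination of classes $\theta(\gamma)$ with
$\gamma\in\ker c$.
\end{pro}

Since $p_1=c_1^2-2c_2$, Theorem~\ref{thm:kreck} and Lemma~\ref{lem:bord}(1)
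give the following case of the theorem of Wall and Jupp.

\begin{cor}\label{cor:wj}
Let $X$ and $Y$ be nonsingular projective rationally connected 3-folds with
trivial Brauer group, primitive $c_1$ and equal $b_3$. If an isomorphism
$H^2(X)\cong H^2(Y)$ preserves $c_1$, the cubic form and the linear form $c_2$,
then $X\approx Y$.
\end{cor}

\subsection{Blowups and flops}

Let $X$ be a simply connected compact complex 3-fold, and put $G=H_2(X)$ and
$c=c_1(X)$. Let $\sigma\colon X'\to X$ be the blowup of disjoint nonsingular
connected curves $C_1,\dots,C_s$, with classes $\beta_i$ and genera $g_i$.
Write $E_i$ for the exceptional divisors and $f_i$ for the classes of their
fibres. The maps $\sigma_*$ and $-E_i\cdot{}$ give a decomposition
\[
H_2(X')=G\oplus\z f_1\oplus\dots\oplus\z f_s.
\]
The summand $G$ is the image of $H_2(X\setminus\bigcup C_i)=H_2(X)$. The class
$c_1(X')$ is $c$ on $G$ and is $1$ on each $f_i$. We have
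\begin{equation}\label{eq:numbers}
b_3(X')=b_3(X)+2\sum g_i,\qquad
c_1(X')^3=c_1(X)^3+\sum\bigl(2g_i-2-2c(\beta_i)\bigr).
\end{equation}
In the next two lemmas we assume that $c$ is primitive.

\begin{lem}\label{lem:q}
$q(X')=q(X)-\sum\beta_if_i+\sum(g_i-1)f_i^2$.
\end{lem}

\begin{proof}
By the K\"unneth formula,
\[
H_4(K(G\oplus\z^s))=H_4(K(G))\oplus\bigoplus_i Gf_i\oplus H_4(K(\z^s)).
\]
We have $c_1(X')=\sigma^*c-\sum E_i$ and $\sigma_*[E_i]=0$, so the first
component of $q(X')$ is $q(X)$. The coefficient of $f_i$ is found by capping
with $-E_i$ and projecting to $G$. It is
$\sigma_*(-E_i\cdot c_1(X'))=\sigma_*(E_i^2)=-\beta_i$. The last component is
determined by the numbers $c_1(X')E_iE_j$, which are $2g_i-2$ for $i=j$ and $0$
otherwise.
\end{proof}

\begin{lem}\label{lem:cut}
Let $C\subset X$ be a nonsingular rational curve whose class $\gamma\in G$ has
infinite order.
\begin{enumerate}
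\item Let $X'$ be the blowup of $C$, and $i\colon G\to G\oplus\z f$ the
inclusion. Then $[X']-i_*[X]$ depends only on $(G,c)$ and $\gamma$, and not
otherwise on $X$ or $C$.
\item Suppose that $C$ is a $(-1,-1)$-curve, with flop $X^+$. Identify
$H_2(X^+)=H_2(X\setminus C)=G$. Then $c_1(X^+)=c$ and
$[X^+]=[X]-\theta(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $X^*$ for $X'$ or $X^+$; in the second case let $i$ be the identity. We
have $X=V\cup U$ and $X^*=V\cup U^*$, where $U$ is a closed tubular
neighbourhood of $C$. All the pieces, and their common boundary, are simply
connected. The two first Chern classes agree on $V$, and $H_2(V)=G$. Let $D$ be
the closed manifold $U^*\cup(-U)$.

In $(X\sqcup D)\times[0,1]$, glue together the two copies of $U\times\{1\}$.
The result is a simply connected oriented bordism $W$ from $X\sqcup D$ to
$X^*$, homotopy equivalent to $V\cup U\cup U^*$. The homology of
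$(U,\partial U)$ vanishes below degree 4, so
\[
H_2(W)=H_2(X^*)\quad\text{and}\quad H_2(D)=H_2(U^*).
\]
Restricting to $X^*$ shows that $w_2(W)\equiv c_1(X^*)$. Hence
\[
[X^*]=i_*[X]+[D,\psi],
\]
where $\psi$ is the natural map $H_2(U^*)\to H_2(X^*)$. The group $H_2(U^*)$ is
free, with a basis mapping to $\gamma,f$ in case~1 and to $\gamma$ in case~2.
Thus $\psi$ is injective, and every rational class of degree 2 on $D$ extends
to $W$. So all characteristic numbers of $D$ are differences of those of $X^*$
and $X$.

For the blowup, put $n=\deg N_{C/X}=c(\gamma)-2$. For $x\in H^2(X,\Q)$, the
usual formulas give
\begin{equation}\label{eq:blow}
\begin{aligned}
(x+tE)^3-x^3&=-3t^2x(\gamma)-t^3n,\\
p_1(X')(x+tE)-p_1(X)x&=-3x(\gamma)-tn.
\end{aligned}
\end{equation}
By Lemma~\ref{lem:bord}(1), the class of $D$ in the bordism group of the free
pair $\z\gamma\oplus\z f$ depends only on $n$. This proves~1.

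For the flop, put $m=x(\gamma)$. The class $x^+$ corresponding to $x$ pulls
back to $x+mE$ on the common blowup, and has degree $-m$ on the flopped curve.
Applying \eqref{eq:blow} on both sides with $n=-2$ gives
\[
(x^+)^3=x^3-m^3,\qquad p_1(X^+)x^+=p_1(X)x-4m.
\]
Choose $u_0\in G$ with $c(u_0)=1$. By \eqref{eq:theta} and
Lemma~\ref{lem:bord}(1), applied to the free pair $\z\gamma\oplus\z u_0$, we
get $[D,\psi]=-\theta(\gamma)$.
\end{proof}

\section{Curves in prescribed classes}\label{sec:curves}

In this section $X$ is a nonsingular projective rationally connected 3-fold.

\subsection{Very free classes}

\begin{dfn}
Let $P(X)\subset H_2(X)$ be the set of classes $h_*[\p^1]$, where
$h\colon\p^1\to X$ is \emph{very free}, that is, $h^*T_X$ is ample. We call a
class $\pi\in H_2(X)$ \emph{interior} if its image in $H_2(X,\R)$ lies in the
interior of the convex cone spanned by $P(X)$.
\end{dfn}

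\begin{lem}\label{lem:P}
\begin{enumerate}
\item $P(X)$ is closed under addition and generates the group $H_2(X)$.
\item If $\pi$ is interior and $\beta\in H_2(X)$, then $\beta+N\pi\in P(X)$ for
all $N\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
Two very free curves can be moved to pass through a common point, and their
union then smooths to a very free curve. Since $H^2(X,\oo_X)=0$, every class in
$H^4(X)=H_2(X)$ is a Hodge class. Voisin \cite{Voi06} proved the integral Hodge
conjecture for uniruled 3-folds, so this group, torsion included, is generated
by classes of curves. By Tian and Zong \cite[Theorem~1.3]{TZ14}, every 1-cycle
on $X$ is rationally equivalent to an integral combination of rational curves.
Finally, a rational curve with sufficiently many suitable very free teeth
attached smooths to a very free curve \cite[II.7.9--7.10]{Kol96}. So its class
is a difference of elements of $P(X)$. This proves~1.

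Choose $\gamma_1,\dots,\gamma_r\in P(X)$ that generate $H_2(X)$ and span a cone
with $\pi$ in its interior. Then $k\pi=\sum a_i\gamma_i$ for some positive
integers $k$ and $a_i$. Write each of the classes $\beta+l\pi$, for $0\le l<k$,
as an integral combination of the $\gamma_i$. Adding a large multiple of $k\pi$
makes all the coefficients positive. This proves~2.
\end{proof}

\subsection{Interpolation}

\begin{lem}\label{lem:curves}
Fix an interior class $\pi$, a class $\beta$ and an integer $g\ge0$. Fix also
$s\ge0$ distinct points $P_j\in X$ and lines $\ell_j\subset T_{P_j}X$. The
following holds for all $N\gg0$. For every closed subset $W\subset X$ of
dimension at most 1, there is a nonsingular connected curve $B\subset X$ of
genus $g$ and class $\beta+N\pi$ such that:
\begin{enumerate}
\item $B$ passes through each $P_j$ with tangent line $\ell_j$;
\item $B\cap W\subset\{P_1,\dots,P_s\}$;
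\item if $g=0$, then $T_X|_B(-\sum P_j)$ is ample.
\end{enumerate}
\end{lem}

\begin{proof}
Rationally connected varieties over the function field of a curve satisfy weak
approximation at places of good reduction \cite{HT06}. Applied to
$X\times\p^1\to\p^1$, this gives $h\colon\p^1\to X$ and distinct points $z_j$
with $h(z_j)=P_j$ and $dh(T_{z_j}\p^1)=\ell_j$. We also require $h$ to pass
through a very general pair of points, which forces it to be very free.

Let $C$ be a nonsingular projective curve of genus $g$, and $A$ an effective
divisor on $C$ of degree $g+2$. Choose $\varphi\colon C\to\p^1$ of degree
greater than $2s+3g$ and unbranched over the $z_j$. Pick
$t_j\in\varphi^{-1}(z_j)$, and put $Z=2\sum t_j$ and $v_0=h\circ\varphi$. The
bundle $v_0^*T_X$ is a sum of line bundles of degree at least $\deg\varphi$, so
$v=v_0$ satisfies
\begin{equation}\label{eq:van}
H^1\bigl(C,v^*T_X(-Z-A)\bigr)=0.
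\end{equation}
If $D$ is effective of degree at most 2, then $|A-D|\ne\emptyset$. So
\eqref{eq:van} implies
\begin{equation}\label{eq:van2}
H^1\bigl(C,v^*T_X(-Z-D)\bigr)=0\quad\text{for all such }D.
\end{equation}

For $N\gg0$, the class $\gamma=\beta+N\pi-v_{0*}[C]$ is in $P(X)$. Take
$t\in C$ outside $Z\cup A$. By \eqref{eq:van2}, we can deform $v_0$, keeping it
fixed on $Z$, so that $v_0(t)$ is a general point of $X$. Attach at $t$ a very
free curve of class $\gamma$. The vanishing \eqref{eq:van} also holds on the
nodal curve $C\cup\p^1$, because the pullback of $T_X$ to $\p^1$, twisted by
$\oo(-1)$, has no $H^1$. This nodal curve is the central fibre of the blowup of
$C\times\mathbb A^1$ at $(t,0)$. By \cite[II.1.7]{Kol96} the map extends to
nearby fibres, fixed on $Z$. We obtain $v\colon C\to X$ of class $\beta+N\pi$
with $v|_Z=v_0|_Z$. By semicontinuity it satisfies \eqref{eq:van}, and hence
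\eqref{eq:van2}.

Consider the deformations of $v$ that are fixed on $Z$. For distinct
$t,t'\notin Z$, \eqref{eq:van2} shows that the conditions
\[
v(t)=v(t'),\qquad dv(t)=0,\qquad v(t)\in W\cup\{P_1,\dots,P_s\}
\]
have codimension at least 3, 3 and 2. They depend on 2, 1 and 1 parameters
respectively. Since $v|_Z$ is an embedding, a general deformation is an
embedding whose image satisfies 1 and~2. Statement~3 follows from
\eqref{eq:van}.
\end{proof}

\begin{lem}\label{lem:interior}
Let $X'\to X$ be the blowup of disjoint nonsingular connected curves
$C_1,\dots,C_s$. If $\pi$ is interior on $X$ and $\eta\in H_2(X)$, then
$N\pi+\eta-\sum f_i$ is interior on $X'$ for all $N\gg0$.
\end{lem}

\begin{proof}
A general deformation of a very free curve misses the $C_i$, so
$P(X)\subset P(X')$. By Lemma~\ref{lem:curves}, there is a nonsingular rational
curve $B_i$ that meets $C_i$ at a single point $P$, is not tangent to it there,
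misses the other centres, and has $T_X|_{B_i}(-P)$ ample. The restriction of
$T_{X'}$ to the proper transform of $B_i$ contains $T_X|_{B_i}(-P)$ as a
subsheaf of full rank, so it is ample. Thus $[B_i]-f_i\in P(X')$. Now write
\[
N\pi+\eta-\sum f_i=\Bigl(N\pi+\eta-\sum[B_i]\Bigr)+\sum\bigl([B_i]-f_i\bigr).
\]
The first term is interior on $X$ for $N\gg0$, and the classes $[B_i]-f_i$ form
a basis of a complement to $H_2(X,\R)$.
\end{proof}

\section{Construction of diffeomorphic models}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. Clearly 3 implies~2. The group
$\Tors H^3$ is unchanged by blowups with nonsingular centres \cite{AM72}, so by
weak factorisation \cite[Theorem~0.3.1]{AKMW02} it is the same for all models.
Thus 2 implies~1.

Assume~1. By universal coefficients, $\Tors H_2(X)\cong\Tors H_2(Y)$. We
prove~3 in four steps. Until the final flops, all the 3-folds are projective,
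and we keep the names $X$ and $Y$ after the blowups of the first and third
steps.

\subsection{Matching the numerical invariants}

Blow up curves, at least one on each 3-fold, until $b_2(X)=b_2(Y)\ge3$. Both
first Chern classes are now primitive. Choose $g,g'\ge0$ with
\[
b_3(X)+2g=b_3(Y)+2g'.
\]
Every large integer is the anticanonical degree of a nonsingular connected
curve of genus $g$ on $X$. To see this, take an interior class $\pi$, note that
$c_1(\pi)>0$, and apply Lemma~\ref{lem:curves} to finitely many classes $\beta$
whose degrees cover all residues mod $c_1(\pi)$. The same holds for genus $g'$
on $Y$. Both numbers $c_1^3$ are even. By \eqref{eq:numbers}, we can therefore
blow up one more curve on each side so that $X$ and $Y$ have the same $b_2$,
$b_3$ and $c_1^3$.

\subsection{Matching an interior class}

We claim that there is an isomorphism $H_2(X)\cong H_2(Y)$ that preserves $c_1$
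and takes some interior class to an interior class.

Write each group as $\Tors H_2\oplus\z^{r-1}\oplus\z$, with $c_1$ the last
coordinate. Each open cone of Section~\ref{sec:curves} meets the hyperplane
$c_1=1$ in a nonempty open set. So for a large prime $p$ there are interior
classes $(0,v,p)$ on $X$ and $(0,v',p)$ on $Y$, with $v,v'\not\equiv0$ mod $p$.
As $r-1\ge2$, the group $SL_{r-1}(\z)$ is transitive on nonzero vectors mod
$p$. Hence $v'=Av+pw$ for some $A\in SL_{r-1}(\z)$ and $w\in\z^{r-1}$. The map
$(z,t)\mapsto(Az+tw,t)$, together with any isomorphism of the torsion
subgroups, proves the claim.

From now on $X$ and $Y$ have the same pair $(G,c)$, and $\pi\in G$ is interior
on both.

\subsection{Matching the quadratic forms}

Write $G=\z u_0\oplus\ker c$ with $c(u_0)=1$. By Lemma~\ref{lem:bord}(2), the
difference $q(X)-q(Y)$ is $au_0^2$ plus a sum of products with one factor in
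$\ker c$. Pairing with $c^2$ gives $2a=c_1(X)^3-c_1(Y)^3=0$.

Take a finite generating set of $G$ that contains $0$, and add $N\pi$ to each
of its elements. The resulting classes $\beta_1,\dots,\beta_s$ still generate
$G$. So we can write
\begin{equation}\label{eq:delta}
q(X)-q(Y)=\sum\beta_i\delta_i\quad\text{with}\quad\delta_i\in\ker c.
\end{equation}
For $N\gg0$, Lemma~\ref{lem:curves} represents the $\beta_i$ by disjoint
nonsingular elliptic curves, both on $X$ and on $Y$. Let $X_1$ and $Y_1$ be the
blowups of these curves, with fibre classes $f_i$ and $f_i'$. Define an
isomorphism
\[
\psi\colon H_2(X_1)\to H_2(Y_1),\qquad
\psi|_G=\mathrm{id},\qquad \psi(f_i)=f_i'+\delta_i.
\]
It preserves $c_1$. By Lemma~\ref{lem:q} and \eqref{eq:delta},
\[
\psi_*q(X_1)=q(X)-\sum\beta_i(f_i'+\delta_i)=q(Y)-\sum\beta_if_i'=q(Y_1).
\]
By Lemma~\ref{lem:interior}, for $M\gg0$ the class $M\pi-\sum f_i$ and its
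image $M\pi-\sum\delta_i-\sum f_i'$ are both interior.

We replace $X,Y$ by $X_1,Y_1$ and identify their pairs by $\psi$. So $X$ and
$Y$ have the same Betti numbers, the same pair $(G,c)$, a common interior class
$\pi$, and $q(X)=q(Y)$.

\subsection{Matching the bordism classes}

Put $\alpha=[X]-[Y]\in\Omega(G,c)$. Then $q(\alpha)=0$, so $X$ and $Y$ have the
same $c_1^3$. On both, $c_1c_2=24\chi(\oo)=24$, so $p_1c_1=c_1^3-48$. Hence
$p_1c[\alpha]=0$. By Proposition~\ref{pro:flops}, $\alpha$ is an integral
combination of classes $\theta(\gamma)$ with $\gamma\in\ker c$.

\paragraph{Choice of classes}
Let $G'=G\oplus\z f$, and extend $c$ by $c(f)=1$. Let $i\colon G\to G'$ be the
inclusion, and define
\[
j\colon G\to G',\qquad j(\gamma)=\gamma-c(\gamma)f.
\]
The image of $j$ lies in the kernel of $c$, and $j(\gamma)=i(\gamma)$ when
$c(\gamma)=0$. So $i_*\alpha$ is an integral combination of classes
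$\theta(j\gamma)$. By Lemma~\ref{lem:bord}(3), each $\theta(j\gamma)$ is an
integral combination of the $\theta(j(\gamma+kN\pi))$ for $1\le k\le4$. Taking
$N\gg0$ and allowing repetitions, we obtain
\begin{equation}\label{eq:sum}
i_*\alpha=\sum_a\theta(j\gamma_a)-\sum_b\theta(j\gamma'_b),
\end{equation}
where, by Lemma~\ref{lem:curves}, the $\gamma_a$ are the classes of disjoint
nonsingular very free rational curves $\Gamma_a\subset X$, and the $\gamma_b'$
are the classes of such curves $\Gamma_b'\subset Y$.

\paragraph{Making the curves floppable}
Let $\Gamma$ be one of the $\Gamma_a$, with class $\gamma$, and put
$d=c(\gamma)$. Its normal bundle $\mathcal N$ is ample of rank 2 and degree
$d-2$, so $h^0(\mathcal N)=d$. We can choose distinct points
$P_1,\dots,P_d\in\Gamma$ and lines $\bar\ell_k\subset\mathcal N|_{P_k}$ so that
the subsheaf
\[
\mathcal N'=\{\nu\in\mathcal N\mid \nu(P_k)\in\bar\ell_k\text{ for all }k\}
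\]
has no nonzero global section. Indeed, given a nonzero section that satisfies
the conditions chosen so far, take a new point where it does not vanish and a
line that does not contain its value. This lowers the dimension of the space of
sections by exactly one. Since $\mathcal N'$ has degree $-2$, it is
$\oo(-1)^{\oplus2}$. Lift each $\bar\ell_k$ to a line
$\ell_k\subset T_{P_k}X$.

Make these choices for all the $\Gamma_a$, and likewise for all the
$\Gamma_b'$. Apply Lemma~\ref{lem:curves} with $g=0$ and $W=\bigcup\Gamma_a$.
For every $M\gg0$ it gives a nonsingular rational curve $B\subset X$ of class
$M\pi$ that passes through all the chosen points in the chosen directions, and
meets the $\Gamma_a$ nowhere else. We construct $B'\subset Y$ in the same way,
\emph{with the same $M$}. Let $X_2$ and $Y_2$ be the blowups of $B$ and $B'$.
Both have the pair $(G',c)$.

The proper transform of $\Gamma$ on $X_2$ has class $\gamma-df=j\gamma$, and
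its normal bundle is $\mathcal N'$. To check the latter, choose analytic
coordinates at $P_k$ with $\Gamma=\{y=z=0\}$ and $B=\{x=z=0\}$. In the chart
$(x,y,z'=z/x)$ the proper transform is $\{y=z'=0\}$, and its normal frame
$\partial_y,\partial_{z'}$ maps to $\partial_y,x\partial_z$. Thus the
$\Gamma_a$ become disjoint $(-1,-1)$-curves on $X_2$, and the $\Gamma_b'$
become disjoint $(-1,-1)$-curves on $Y_2$. Their classes have infinite order,
because $X_2$ and $Y_2$ are projective.

\paragraph{Conclusion}
Since $B$ and $B'$ have the same class, Lemma~\ref{lem:cut}(1) gives
\[
[X_2]-[Y_2]=i_*\alpha.
\]
In particular the difference does not depend on $M$, which is why we could
choose the $\Gamma_a$ and $\Gamma_b'$ before $B$ and $B'$. Let $X^+$ and $Y^+$
be the flops of all the curves just constructed. By Lemma~\ref{lem:cut}(2) and
\eqref{eq:sum},
\[
[X^+]-[Y^+]=i_*\alpha-\sum_a\theta(j\gamma_a)+\sum_b\theta(j\gamma_b')=0.
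\]
The 3-folds $X_2$ and $Y_2$ have the same Betti numbers, and flops preserve the
Euler number and simple connectedness. Theorem~\ref{thm:kreck} gives
$X^+\approx Y^+$. This proves Theorem~\ref{thm:main}. \qed

\section{Conic bundles}\label{sec:cb}

For conic bundles, the isometries of the Picard lattice of the base do the work
of the flops, and every model that we use is projective.

\subsection{Ramification data and numerology}

We refer to \cite{AM72, Sar82, Pro18} for the following facts. Over a
nonsingular projective rational surface, every nodal curve with an admissible
double cover, nontrivial over each component, is the ramification data of a
standard conic bundle. These data determine the Brauer class of the generic
fibre, and so the square birational class. In particular, let $X/S$ be standard
with discriminant $\Delta$, and blow up a point of $S$ that is not a node of
$\Delta$. Then $X/S$ is square birational to a standard conic bundle over the
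blowup, whose discriminant is the proper transform of $\Delta$.

Suppose that $\Delta\ne\emptyset$. Then $-K_X$ has degree 1 on a component of a
degenerate fibre. So $c_1(X)$ is primitive and $H^2(X)=\Pic S\oplus\z K_X$. For
divisors $D,D',D''$ on $S$ we have (see also \cite{HSY26})
\begin{equation}\label{eq:cb}
\begin{gathered}
DD'D''=0,\qquad -K_XDD'=2D\cdot D',\qquad K_X^2D=-(4K_S+\Delta)\cdot D,\\
c_2D=(\Delta-2K_S)\cdot D,\qquad -K_Xc_2=24,\qquad b_3(X)=2p_a(\Delta)-2.
\end{gathered}
\end{equation}
Thus the invariants in Corollary~\ref{cor:wj} are determined by the number
$(-K_X)^3$ and the lattice $\Pic S$ with its two vectors $K_S$ and $\Delta$.

\subsection{Proof of Theorem~\ref{thm:cb}}

Let $p$ be the common arithmetic genus. All the modifications below preserve
$p$ and the Brauer group.

\paragraph{The lattice}
On each base, blow up nonsingular points of the discriminant, at least one,
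until the two values of $\Delta^2$ are equal and negative. Then the two values
of $K\cdot\Delta=2p-2-\Delta^2$ are also equal. Next blow up points off the
discriminant, at least one on each base, until the Picard ranks are equal to
the same large number $\rho\ge6$. This lowers $K^2=10-\rho$ and fixes the other
two numbers. So we may assume that, on each base, $K$ and $\Delta$ span a
negative definite lattice $\Lambda$ of rank 2, with the same Gram matrix.

The exceptional curves of the two kinds have intersection numbers $(-1,1)$ and
$(-1,0)$ with $(K,\Delta)$. These vectors generate $\z^2$, so $\Lambda$ is
primitive. Its orthogonal complement $\Lambda^\perp$ has signature
$(1,\rho-3)$, and it is even because $K$ is characteristic.

As the Picard lattice is unimodular, it glues the discriminant groups of
$\Lambda$ and $\Lambda^\perp$ by an isomorphism. If a class $x$ has components
$m\in\Lambda^*$ and $n\in(\Lambda^\perp)^*$, then
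\[
n^2=x^2-m^2\equiv K\cdot m-m^2\pmod{2\z}.
\]
Therefore the identification of the two copies of $\Lambda$ induces an isometry
between the discriminant quadratic forms of the two complements. These
complements are even and indefinite, with the same signature and rank at
least~4, and their discriminant groups have at most 2 generators. By Nikulin
\cite[1.13.3 and 1.14.2]{Nik80}, any isometry between the discriminant forms of
two such lattices comes from an isometry of the lattices. Gluing, we get an
isometry $\Pic S\cong\Pic T$ that matches the canonical classes and the
discriminants.

\paragraph{The anticanonical degree}
Both degrees are even, so after exchanging the two sides if necessary we have
\[
(-K_X)^3-(-K_Y)^3=2k\ge0.
\]
Blow up $k$ further distinct points off the discriminant on each base, and pull
back the conic bundles. The isometry extends, and each degree drops by $6k$.

Over each new exceptional curve $E\subset S$, the 3-fold $X$ contains the
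surface $F=E\times\p^1$. Perform the elementary transformation centred on
$C=E\times\{\mathrm{pt}\}$: blow up $C$, and contract the proper transform of
$F$ along its fibres over $E$ onto a curve $C'$. The result is a standard conic
bundle over $S$ with the same discriminant. It is projective because $-K$ is
ample over $S$.

We have $\deg N_C=-1$. The proper transform of $F$ has normal bundle
$\oo(-1,-1)$, so $\deg N_{C'}=-2$. By \eqref{eq:numbers}, the blowup lowers
$(-K)^3$ by 4 and the contraction raises it by 2. After these $k$
transformations of $X$ the two degrees agree. Now \eqref{eq:cb} and
Corollary~\ref{cor:wj} finish the proof. \qed

\subsection{Proof of Corollary~\ref{cor:bcz}}

By \eqref{eq:cb}, $p=p_a(\Delta)\ge1$. A nonsingular curve of bidegree
$(2,p+1)$ on $T=\p^1\times\p^1$ has genus $p$, so it has a connected \'etale
double cover. Let $Y/T$ be a standard conic bundle with these ramification
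data. The discriminant has degree 2 over one ruling, so $Y$ is rational
\cite{Isk87}. In particular $\Br Y=0$, and Theorem~\ref{thm:cb} gives the first
statement.

Now let $X/\p^2$ be a standard conic bundle whose discriminant is a nonsingular
curve of degree 12. It has $\Br X=0$ because $\Delta$ is connected
\cite{Zag77, Pro18}. It is birationally rigid by Sarkisov's theorem, because
$|4K_{\p^2}+\Delta|\neq\emptyset$; see \cite{Sar82} and
\cite[Section~4]{Cor00}. The model $X'/S'$ of Theorem~\ref{thm:cb} is square
birational to $X/\p^2$, so it is rigid and irrational, and its pliability is a
point. It is diffeomorphic to $Y'$, which is rational, and whose pliability
contains $Y'/T'$, $\p^3$ and the quadric 3-fold. So none of the three
properties is determined by the diffeomorphism type. \qed

\section{$dP_4$ fibrations}\label{sec:dp4}

\begin{pro}
There are nonsingular Mori fibre spaces $X/\p^1$ and $Y/\p^1$, fibred in del
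Pezzo surfaces of degree 4, such that $X$ is a rational Fano 3-fold, $Y$ is
irrational, and $X\approx Y$.
\end{pro}

\noindent The two 3-folds are known: they belong to the two families of height
10 studied by Hassett, Kresch and Tschinkel \cite{HKT}. We only need to compare
their invariants. In both cases $H$ denotes the hyperplane class, $E$ the
exceptional divisor and $L$ the class of a fibre.

\begin{proof}
Let $X$ be the blowup of a nonsingular quadric 3-fold along a nonsingular
intersection with two further quadrics. This curve has degree 8 and genus 5.
The pencil $L=2H-E$ defines the fibration, and $-K_X=H+L$ is ample.

Let $V$ be a nonsingular cubic 3-fold, which is irrational \cite{CG72}. Take a
general line $\ell\subset V$, so that $N_{\ell/V}=\oo^{\oplus2}$, and a general
plane $\Pi\supset\ell$. Then $\Pi\cap V=\ell\cup C$, where $C$ is a nonsingular
conic meeting $\ell$ in two points. Blow up $C$. As in
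Section~\ref{sec:main}, the normal bundle of the proper transform of $\ell$ has
degree $-2$, and its sections are the sections of $N_{\ell/V}$ that point along
$\Pi$ at the two points. The image of such a section in
$N_{\Pi/\p^4}|_\ell=\oo(1)^{\oplus2}$ vanishes twice, hence is zero. As $\Pi$
is not tangent to $V$ at a general point of $\ell$, the section is zero. So
$\ell$ becomes a $(-1,-1)$-curve. Let $Y$ be its flop.

The pencil $L=H-E$ has base scheme $\ell$ and degree $-1$ on it. It therefore
becomes free on $Y$, with the flopped curve as a section. The system
$|-K|=|2H-E|$ is free and has degree zero only on $\ell$. Hence $-K_Y$ is ample
over $\p^1$, and $Y/\p^1$ is a projective Mori fibre space.

On both 3-folds, $-K$ and $L$ form a basis of $H^2$, the Brauer group is
trivial, and
\[
(-K)^3=14,\quad K^2L=4,\quad L^2=0,\quad -Kc_2=24,\quad Lc_2=8,\quad b_3=10.
\]
Here the degrees are $54+8-48$ and $24-2-8$ by \eqref{eq:numbers}, and $Lc_2$
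is the Euler number of a nonsingular fibre. Corollary~\ref{cor:wj} applies.
\end{proof}

\appendix

\section{Bordism of $K(G,2)$}

We prove Lemma~\ref{lem:bord} and Proposition~\ref{pro:flops}.

\subsection{Notation}

Given a pair $(G,c)$, choose a decomposition
\[
G=\bigoplus_{i=0}^n(\z/m_i)\,u_i,\qquad m_0=0,\quad c(u_0)=1,\quad
c(u_i)=0\ \text{for }i>0,
\]
where $\z/0=\z$. Let $F$ be the free abelian group on $u_0,\dots,u_n$, with the
induced homomorphism $c$, and let $R=\ker(F\to G)$.

We have $H_1(K(G))=H_3(K(G))=0$. By Whitehead \cite{Whi50}, $H_4(K(G))$ is the
direct sum of the following cyclic groups:
\begin{itemize}
\item for $i<j$, a group $\z/(m_i,m_j)$ generated by $u_iu_j$;
\item for each $i$, a group generated by a class $u_i^{[2]}$ with
$2u_i^{[2]}=u_i^2$. This group is $\z/m_i$ for $m_i$ odd and $\z/2m_i$ for
$m_i$ even.
\end{itemize}
It follows that, in $H_4(K(G))$,
\begin{equation}\label{eq:wh}
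\sum_{i\le j}a_{ij}u_iu_j=0\quad\Longleftrightarrow\quad
a_{ij}\in m_i\z+m_j\z\ \text{ for all }i\le j.
\end{equation}

\subsection{Reduction to free groups}

A line bundle $L$ on $M$ with a spin structure on $TM\oplus L$ is the same
thing as a $\mathrm{Spin}^c$ structure. Since
$K(G)=\C\p^\infty\times K(\ker c)$, we have
\[
\Omega(G,c)=\Omega_6^{\mathrm{Spin}^c}\bigl(K(\ker c)\bigr).
\]
In degrees $0$ to $6$, the $\mathrm{Spin}^c$ bordism groups of a point are
\cite{Sto68}
\[
\z,\ 0,\ \z,\ 0,\ \z^2,\ 0,\ \z^2.
\]
If $G$ is free, the homology of $K(\ker c)$ is free and lies in even degrees.
In that case no differential of the Atiyah--Hirzebruch spectral sequence enters
or leaves total degree 6, and $\Omega(G,c)$ is torsion free.

\begin{lem}\label{lem:onto}
The map $\Omega(F,c)\to\Omega(G,c)$ is surjective.
\end{lem}

\begin{proof}
For $m>0$ there is a fibration $K(\z)\to K(\z/m)\to K(\z,3)$. The homology of
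the fibre is free and lies in even degrees, and the base has $H_2=H_4=H_6=0$.
By the Serre spectral sequence, $H_k(K(\z))\to H_k(K(\z/m))$ is onto for
$k=0,2,4,6$. The same then holds for finite products of these spaces: since
$H_1=H_3=0$, the K\"unneth formula has no Tor terms in these degrees.

So the map of Atiyah--Hirzebruch spectral sequences is onto on $E^2$ in total
degree 6. All classes of that degree in the source are permanent cycles. Hence
the map is onto on $E^\infty$, and therefore on the bordism groups.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:bord}}
Rationally, $\Omega(G,c)$ is the oriented bordism group of $K(G)$. This is
$H_6(K(G),\Q)\oplus H_2(K(G),\Q)$, and it is detected by the numbers $x^3$ and
$p_1x$. For $G$ free there is no torsion, which proves~1.

For 2, Lemma~\ref{lem:onto} allows us to assume that $G=F$. On an oriented
6-manifold, Wu's formula gives $w_2x^2=Sq^2(x^2)=(Sq^1x)^2=0$ for every
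integral class $x$ of degree 2. The coefficient of $u_i^{[2]}$ in $q(\alpha)$
is $cx_i^2[\alpha]$, where $x_0,\dots,x_n$ is the dual basis. So it is even, as
required.

For 3, functoriality reduces us to the free pair with basis
$u_0,\gamma,\delta$. By \eqref{eq:theta}, the characteristic numbers of
$\theta(\gamma+k\delta)$ are polynomials in $k$ of degree at most~3. Their
fourth differences vanish, and we conclude by~1. \qed

\subsection{Proof of Proposition~\ref{pro:flops}}

\paragraph{A good lift}
Lift $\alpha$ to $\tilde\alpha\in\Omega(F,c)$. Then $p_1c[\tilde\alpha]=0$. The
class $q(\tilde\alpha)$ is a sum of products, and it maps to zero in
$H_4(K(G))$. By \eqref{eq:wh}, it is a sum of products $rw$ with $r\in R$ and
$w\in F$. The elements with $c(w)=1$ generate $F$, so we may assume that
$c(w)=1$ in every term.

Given such $r$ and $w$, consider $S^2\times\p^2$, with the sphere mapping to
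$r$ and a line of $\p^2$ mapping to $w$. Since $c(r)=0$, the pullback of $c$ is
the hyperplane class of $\p^2$, which reduces to $w_2$. So we get an element of
$\Omega(F,c)$. It has $q=rw$ and $p_1c=0$. Its image in $\Omega(G,c)$ is zero,
because there it bounds $D^3\times\p^2$. Subtracting elements of this kind, we
may assume that
\[
q(\tilde\alpha)=0\quad\text{and}\quad p_1c[\tilde\alpha]=0.
\]
It is enough to prove the proposition for $\tilde\alpha$.

\paragraph{The index polynomial}
For $x\in\Hom(F,\z)$, the index of the $\mathrm{Spin}^c$ Dirac operator twisted
by $x$ is the integer
\[
\chi(x)=\Bigl(\tfrac16\bigl(x+\tfrac c2\bigr)^3
-\tfrac1{24}p_1\bigl(x+\tfrac c2\bigr)\Bigr)[\tilde\alpha]
=\Bigl(\tfrac16x^3-\tfrac1{24}p_1x\Bigr)[\tilde\alpha].
\]
The second equality holds because every characteristic number involving $c$
vanishes. For the same reason $\chi(x+c)=\chi(x)$. Regard the elements of $F$
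as linear functions of $x$. Then $\chi$ is an integer-valued polynomial in
$u_1,\dots,u_n$ alone, with terms of degrees 3 and 1 only.

The polynomial $\frac16x^3-\frac1{24}p_1x$ determines a class of $\Omega(F,c)$,
by Lemma~\ref{lem:bord}(1). By \eqref{eq:theta}, the polynomial of
$\theta(\gamma)$ is
\[
T_\gamma=\tfrac16(\gamma^3-\gamma).
\]
So we must show that $\chi$ lies in the group $\mathcal T$ generated by the
$T_\gamma$, for $\gamma\in\z u_1\oplus\dots\oplus\z u_n$. Note that all members
of $\mathcal T$ are integer valued.

Let $a,b,d$ be integral linear forms in $u_1,\dots,u_n$. Then $\mathcal T$
contains
\[
T_{2a}-8T_a=a\quad\text{and}\quad
S(a,b):=T_{a+b}-T_a-T_b=\tfrac12(a^2b+ab^2).
\]
Hence it also contains
\[
S(a,b)-S(a,-b)=a^2b\quad\text{and}\quad S(a+d,b)-S(a,b)-S(d,b)=abd.
\]
An integer-valued polynomial is an integral combination of products of binomial
coefficients. So the cubic part of $\chi$ is an integral combination of the
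monomials $u_i^3/6$, $u_i^2u_j/2$ and $u_iu_ju_k$, with distinct indices.
Subtracting the members of $\mathcal T$ listed above, we reduce $\chi$ to
\[
\sum_{i<j}\tfrac12\varepsilon_{ij}u_i^2u_j+\sum_i\lambda_iu_i,
\qquad\varepsilon_{ij}\in\{0,1\},\quad\lambda_i\in\Q.
\]
Evaluating at a basis vector shows that each $\lambda_i$ is an integer.
Evaluating at a sum of two basis vectors then shows that each
$\varepsilon_{ij}$ is zero. What remains is an integral linear form, and this
lies in $\mathcal T$. \qed

\end{document}
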